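\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\alt}{Alt}
\DeclareMathOperator{\sym}{Sym}
\DeclareMathOperator{\fix}{Fix}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\WL}{WL}
\DeclareMathOperator{\pr}{pr}
\def\cG{\mathcal{G}}
\def\cP{\mathcal{P}}
\def\bull{\hfill$\square$\medskip}

\begin{document}

\title{On the number of collineations of a finite projective plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A classical argument based on Bruck's theorem on subplanes shows that a projective plane of order $q$ has at most $q^{O(\log\log q)}$ collineations.

We prove a polynomial bound: there are fewer than $q^{42}$ collineations, and only the identity survives the individualization of at most $38$ suitable points. The proof rests on a study of permutation groups in which the number of fixed points grows by a fixed power along every chain of point stabilizers, and uses the classification of finite simple groups. As an application, we show that the automorphism group of every finite thick generalized polygon has a base whose size is bounded by an absolute constant.
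\end{abstract}

\maketitle

\section{Introduction}

In 1955, R.~H.~Bruck proved that a proper subplane of a projective plane of order~$q$ has order at most $\sqrt q$ \cite{Bruck}. Thus, adjoining a point to a subplane at least squares its order, and the whole plane is generated by at most $4+\log_2\log_2q$ points. In 1978, G.~Miller turned this observation into an isomorphism test \cite{Miller}. It also shows that the collineation group has a \emph{base}, i.e., a set of points with trivial pointwise stabilizer, of size $O(\log\log q)$. Hence the order of this group is at most $q^{O(\log\log q)}$; for background on bounds of this kind, see \cite{Babai}.

To the best of our knowledge, these have remained the best asymptotic estimates valid for all finite planes. On the other hand, the Desarguesian plane of order $q=p^e$ has about $eq^8$ collineations and a base of size at most~$5$. This leaves the problem of whether the number of collineations of an arbitrary finite plane is polynomial in its order. Our main result solves this problem.

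\begin{theorem}\label{main}
The collineation group of a projective plane of order $q$ has order less than $q^{42}$ and has a base consisting of at most $38$ points.
\end{theorem}

Our approach loosely resembles that in the paper of G.~Chen, Q.~Ren, and I.~Ponomarenko \cite{CRP} on Weisfeiler's deep stabilization. The idea there is to control a deep process by one-point individualizations, applied to an object that is already stable. In that paper the objects are coherent configurations, and projective planes appear in connection with a lower bound on the Weisfeiler-Leman dimension; the size of their groups is not considered. We work with point stabilizers and a subgroup that maximizes a certain weight. Comparing it with all one-point stabilizers gives the inequality on which the proof is based (Lemma~\ref{orbits}).

Very little geometry is needed for this. Given a permutation group $H$, denote by $f(H)$ the number of its fixed points. Let $b$ be a positive integer. We say that a permutation group $G$ is \emph{$b$-lacunary} if $f(G)\ge 1$ and, for all subgroups $H\le K\le G$,
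\begin{equation}\label{gap}
f(H)>f(K)\quad\Rightarrow\quad f(H)^b\ge f(K)^{b+1}.
\end{equation}
By Bruck's theorem, the pointwise stabilizer of a quadrangle in a plane of order~$q$ has a faithful $1$-lacunary action of degree~$q$. The core of the paper is the following statement, the proof of which is elementary.

\begin{theorem}\label{nilp}
Let $G\ne 1$ be a nilpotent $b$-lacunary group of degree $n$. Then
$$
|G|\le \frac{n^{2b+1}}{f(G)^{2b+2}}.
$$
\end{theorem}

It is essential that condition \eqref{gap} is imposed on all pairs of subgroups. For $H=1$, it says only that nonidentity elements have few fixed points, and this is not enough even for abelian groups. Indeed, elementary abelian groups of degree $n$ and order $\exp(\Theta(n^{1/4}\log n))$, whose nonidentity elements fix $O(n^{3/4}\log n)$ points, were recently constructed in~\cite{SRG}.

The passage from nilpotent to arbitrary groups, both in Theorem~\ref{main} and in the next theorem, depends on the classification of finite simple groups.

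\begin{theorem}\label{lac}
There is an absolute constant $c$ such that every $b$-lacunary group has a base of size at most $cb^2$.
\end{theorem}

Some dependence on $b$ is unavoidable. The group $\GL(b+1,p)$ acting on $n=p^{b+1}$ vectors is $b$-lacunary, has no base of size less than $b+1$, and has a nilpotent subgroup of order $n^{b/2}$.

Projective planes are the thick generalized $3$-gons. Theorem~\ref{lac} enables us to extend the main result, apart from the explicit constants, to all thick generalized polygons.

\begin{theorem}\label{polygons}
There is an absolute constant $c'$ such that the automorphism group of every finite thick generalized $d$-gon, $d\ge 3$, has a base of size at most $c'$. In particular, its order is at most $v^{c'}$, where $v$ is the number of points and lines.
\end{theorem}

Let us return to the setting of \cite{CRP}. Denote by $\WL_m(\cG)$ the partition of the $m$-tuples of vertices of a graph $\cG$ computed by the $m$-dimensional Weisfeiler-Leman algorithm $\WL_m$, and by $\pr_k\WL_m(\cG)$ its projection to the first $k$ coordinates. Theorem~\ref{main} implies that for a plane, finding the orbits on tuples of a fixed length is enough for identification.

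\begin{corollary}\label{wl}
Let $\cG$ be the incidence graph of a finite projective plane and $m\ge 40$. If the classes of $\pr_{39}\WL_m(\cG)$ are orbits of $\aut(\cG)$, then $\WL_m$ identifies~$\cG$.
\end{corollary}

We do not claim that the constants $42$ and $38$ are optimal. Note also that a base need not generate the plane, and our results do not give a polynomial-time isomorphism test for projective planes.

Section~\ref{sec:groups} contains notation, the first properties of lacunary groups, and the results we quote from group theory. Theorem~\ref{nilp} is proved in Section~\ref{sec:nilp}. From it we deduce Theorems~\ref{main} and~\ref{lac} and Corollary~\ref{wl} in Section~\ref{sec:proofs}. Generalized polygons are treated in Section~\ref{sec:polygons}.

\section{Permutation groups}\label{sec:groups}

\subsection{Notation}
All sets and groups are finite. Let $G\le\sym(\Omega)$. The set of points fixed by a subgroup or an element $H$ is denoted by $\fix(H)$, so that $f(H)=|\fix(H)|$. The orbit of a point $\alpha$ is denoted by $\alpha^G$, and the conjugacy class of an element $g$ by $g^G$. For a point or a tuple $y$, its pointwise stabilizer is denoted by $G_y$. If $\Delta$ is a $G$-invariant set, then $G^\Delta$ is the group induced by $G$ on~$\Delta$.

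\subsection{Lacunary groups}
The class of $b$-lacunary groups is obviously closed under taking subgroups. We need one more closure property.

\begin{lemma}\label{restr}
Let $G$ be $b$-lacunary, $g\in G$, $C=C_G(g)$, and $\Delta=\fix(g)$. Then $\Delta$ is $C$-invariant, the group $C^\Delta$ is $b$-lacunary, and $f(C^\Delta)\ge f(G)$.
\end{lemma}
\begin{proof}
The first statement is clear. The full preimage $H\le C$ of a subgroup of $C^\Delta$ contains $g$. Therefore $\fix(H)\subseteq\Delta$, and $f(H^\Delta)=f(H)\ge f(G)$. Thus condition~\eqref{gap} for $C^\Delta$ follows from the same condition for~$G$.
\end{proof}

The next lemma is the usual counting argument for finding a base, cf.~\cite{CK}.

\begin{lemma}\label{avoid}
Let $G\le\sym(\Omega)$ be a $b$-lacunary group of degree $n$, and let $T\subseteq G\setminus\{1\}$. If $|T|<n^{j/(b+1)}$ for a positive integer $j$, then $G_y\cap T=\varnothing$ for some $y\in\Omega^j$.
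\end{lemma}
\begin{proof}
Let $g\in T$. Condition \eqref{gap} for $H=1$ and $K=\langle g\rangle$ gives $f(g)\le n^{b/(b+1)}$. Hence the number of $j$-tuples fixed by at least one element of $T$ is at most $|T|\,n^{jb/(b+1)}<n^j$.
\end{proof}

\subsection{Solvable and simple groups}
Let $G$ be a solvable group with Fitting subgroup $F$. By Gasch\"utz's theorem, $F/\Phi(G)$ is a faithful completely reducible $G/F$-module, possibly of mixed characteristic. By the P\'alfy--Wolf theorem, a solvable completely reducible linear group on a finite vector space $V$ has order at most $|V|^{9/4}$. Both results can be found in \cite[Theorems~1.12 and~3.5]{MW}. Applying the second one in each characteristic separately, we obtain the well-known inequality
\begin{equation}\label{pw}
|G|\le |F|^{13/4}.
\end{equation}

The following lemma collects the consequences of the classification that we use directly.

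\begin{lemma}\label{simple}
There is an absolute constant $c_0\ge 1$ such that the following statements hold for every nonabelian simple group $S$:
\begin{enumerate}
\item there are a Sylow subgroup $P$ and an involution $t$ of $S$ such that the $\aut(S)$-orbit of $t$ has length at most $|P|^3$;
\item if $S$ is not an alternating group of degree at least $7$, then $|\aut(S)|\le|P|^{c_0}$ for some Sylow subgroup $P$ of $S$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $S$ be of Lie type in characteristic $p$, and let $P$ be a Sylow $p$-subgroup. The order formulas \cite{Atlas} give $|S|<|P|^3$; this is also true for the Tits group with $p=2$. Statement (1) follows. Since $S$ is generated by two elements, we also have $|\aut(S)|\le|S|^2<|P|^6$. Only finitely many other groups occur in statement (2), so this statement is proved.

Let $S=\alt(d)$, $d\ge5$. The $3\binom d4$ double transpositions form an $\aut(S)$-orbit. A Sylow $2$-subgroup has order at least $2^{\lfloor d/2\rfloor}$, and $3\binom d4\le 8^{\lfloor d/2\rfloor}$. Finally, for the sporadic groups, statement (1) is read off from the centralizer orders in \cite{Atlas}. One can take a Sylow $19$-subgroup for $J_1$, a Sylow $5$-subgroup for $Ly$, and a Sylow $2$-subgroup in all other cases.
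\end{proof}

The last quoted result is due to J.~Kempe, L.~Pyber, and A.~Shalev \cite[Theorem~A]{KPS}. It is not needed for Theorem~\ref{main}.

\begin{theorem}\label{kps}
If every nonidentity element of a group $H\le\sym(d)$ moves at least $\log_2d$ points, then $|H|\le 2^{10d}$.
\end{theorem}

\section{Nilpotent lacunary groups}\label{sec:nilp}

The whole of this section is the proof of Theorem~\ref{nilp}. For positive integers $x$ and $y$, put
$$
\beta(x,y)=\frac{x^{2b+1}}{y^{2b+2}}=x\left(\frac{x^b}{y^{b+1}}\right)^2.
$$
This function decreases in $y$, and
\begin{equation}\label{mult}
\beta(x,y)\,\beta(y,z)=\frac{\beta(x,z)}{y}.
\end{equation}

Suppose that the theorem is false for some $b$, and let $G\le\sym(\Omega)$ be a counterexample of the smallest order. Put $n=|\Omega|$ and $m=f(G)$. Then $1\le m<n$,
\begin{equation}\label{min}
|G|>\beta(n,m),\qquad\text{and}\qquad |H|\le\beta(n,f(H))\quad\text{whenever } 1<H<G.
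\end{equation}

Define the \emph{weight} of a subgroup $H\le G$ to be
$$
w(H)=|H|\,f(H)^b.
$$
The use of such a weight is in the spirit of the measuring argument of A.~Chermak and A.~Delgado \cite{CD}. Among the subgroups having more than $m$ fixed points (the identity subgroup is one of them), choose a subgroup $K$ of maximal weight. Put
$$
\Gamma=\fix(K)\quad\text{and}\quad r=|\Gamma|.
$$
Then $K\ne G$, $r>m$, and $r^b\ge m^{b+1}$ by \eqref{gap}. We first compare $K$ with the one-point stabilizers.

\begin{lemma}\label{orbits}
For every $\alpha\in\Omega\setminus\fix(G)$, we have $|\alpha^G|>r^2$.
\end{lemma}
\begin{proof}
Since $f(G_\alpha)>m$, condition \eqref{gap} and the choice of $K$ yield
\begin{equation}\label{stab}
|G_\alpha|\,m^{b+1}\le w(G_\alpha)\le |K|\,r^b.
\end{equation}
If $K=1$, then $r=n$ and
$$
|G|\le n\,|G_\alpha|\le n\cdot\frac{n^b}{m^{b+1}}\le\beta(n,m),
$$
contrary to \eqref{min}. Thus $1<K<G$, and so $|K|\le\beta(n,r)$. Now \eqref{min} and \eqref{stab} give
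$$
|\alpha^G|=\frac{|G|}{|G_\alpha|}>\frac{\beta(n,m)\,m^{b+1}}{\beta(n,r)\,r^b}
=r^2\cdot\frac{r^b}{m^{b+1}}\ge r^2,
$$
as required.
\end{proof}

The next two lemmas describe the action of the elements with few conjugates.

\begin{lemma}\label{free}
If $1\ne g\in G$ and $|g^G|<r$, then $\fix(g)=\fix(G)$.
\end{lemma}
\begin{proof}
Put $\Delta=\fix(g)$ and $s=|\Delta|$, and suppose that $s>m$. Let $C=C_G(g)$, and let $L$ be the kernel of the action of $C$ on $\Delta$. Since $g\in L$, we have $L\ne 1$ and $\fix(L)=\Delta$. In particular, $L\ne G$, and \eqref{min} gives
$$
|L|\le\beta(n,s).
$$

By Lemma~\ref{restr}, the nilpotent group $C^\Delta\cong C/L$ is $b$-lacunary and has at least $m$ fixed points. Its order is less than $|G|$. Therefore, if $C^\Delta\ne 1$, then the minimality of $G$ implies that
$$
|C^\Delta|\le\beta(s,m).
$$
This inequality is also true if $C^\Delta=1$, because $s^b\ge m^{b+1}$. From \eqref{mult} and \eqref{min}, it follows that $|C|\le\beta(n,m)/s<|G|/s$. Thus, $s<|g^G|$.

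Take a point $\alpha\in\Delta\setminus\fix(G)$. Every point of $\alpha^G$ is fixed by some conjugate of~$g$, and each conjugate fixes exactly $s$ points. Hence
$$
|\alpha^G|\le s\,|g^G|<|g^G|^2<r^2,
$$
which contradicts Lemma~\ref{orbits}.
\end{proof}

\begin{lemma}\label{inv}
If $g\in G$ and $|g^G|<r$, then $\Gamma^g=\Gamma$.
\end{lemma}
\begin{proof}
Let $D=K\cap C_G(g)$. Then $|K:D|\le|g^G|<r$ and $\fix(D)\supseteq\Gamma$. If this inclusion were strict, then \eqref{gap} would give
$$
w(D)>\frac{|K|}{r}\cdot r^{b+1}=w(K),
$$
contrary to the choice of $K$. Thus $\Gamma=\fix(D)$. Since $g$ centralizes $D$, it leaves this set invariant.
\end{proof}

To finish the proof of Theorem~\ref{nilp}, consider the upper central series $1=Z_0\le Z_1\le\cdots$ of $G$. We claim that $|Z_i|<r$ for all $i$. This is true for $i=0$, because $r>m\ge1$.

Assume that $|Z_i|<r$. For every $g\in Z_{i+1}$, we have $g^G\subseteq gZ_i$ and hence $|g^G|<r$. By Lemma~\ref{inv}, the group $Z_{i+1}$ acts on the nonempty set $\Gamma\setminus\fix(G)$. By Lemma~\ref{free}, none of its nonidentity elements fixes a point of this set. Consequently, $|Z_{i+1}|\le r-m<r$, which proves the claim.

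Since $G$ is nilpotent, the claim shows that $|G|<r$. But $G\ne1$, so by Lemma~\ref{orbits} it has an orbit of length greater than $r^2$. This contradiction proves the theorem.\bull

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Planar groups}
Let $\cP$ be a projective plane of order $q$. A group $G$ of its collineations is said to be \emph{planar} if it fixes each point of some quadrangle. In this case, for every $H\le G$, the points and lines fixed by $H$ form a subplane $\cP(H)$. Denote its order by $q(H)$. We use two classical theorems, see \cite[Theorems~3.7 and~4.3]{HP}:
\begin{enumerate}
\item[(B1)] (Bruck) a proper subplane of a plane of order $q$ has order at most $\sqrt q$;
\item[(B2)] (Baer) if an involutory collineation fixes a quadrangle pointwise, then its fixed subplane has order exactly $\sqrt q$.
\end{enumerate}

\begin{lemma}\label{planar}
A planar group $G$ has faithful $1$-lacunary actions on a set of $q$ points and on a set of $q^2$ points of $\cP$. Its nilpotent subgroups have order at most $q^3$, and its solvable subgroups have order at most $q^{39/4}$.
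\end{lemma}
\begin{proof}
Choose a line $\ell$ and a point $\infty\in\ell$ of the subplane $\cP(G)$. Let $\Omega_1$ consist of the points of $\ell$ other than $\infty$, and let $\Omega_2$ consist of the points not on $\ell$. A subgroup $H\le G$ fixes exactly $q(H)^i$ points of $\Omega_i$, $i=1,2$. Since $q(H)=q$ only for $H=1$, both actions are faithful.

If $H\le K\le G$ and $q(H)>q(K)$, then $\cP(K)$ is a proper subplane of $\cP(H)$, and $q(H)\ge q(K)^2$ by (B1). Thus both actions are $1$-lacunary. The two bounds follow from Theorem~\ref{nilp} for the action on $\Omega_1$ and from inequality~\eqref{pw}.
\end{proof}

\begin{lemma}\label{invol}
A planar group $G$ of even order contains an involution $t$ such that $|t^G|\le q^{16}$.
\end{lemma}
\begin{proof}
Let $R$ be the solvable radical of $G$. If $|R|$ is even, then by Lemma~\ref{planar} any involution of $R$ has the required property. Assume that $|R|$ is odd. Then $G\ne R$, and a minimal normal subgroup of $G/R$ has the form $S^k$ with $S$ nonabelian simple.

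Choose a Sylow subgroup $P\le S$ and an involution $\bar t\in S$ as in Lemma~\ref{simple}(1), and regard $\bar t$ as an element of the first factor of $S^k$. Each conjugate of $\bar t$ in $G/R$ lies in one of the $k$ factors, and each factor contains at most $|P|^3$ of them. So the number of these conjugates is at most $k|P|^3\le|P|^{3k}$. Since $|R|$ is odd, the coset $\bar t$ contains an involution $t\in G$, and
$$
|t^G|\le|R|\,|P|^{3k}.
$$
The preimage of $P^k$ in $G$ is solvable of order $|R|\,|P|^k$, and $|P|^k$ divides the order of a Sylow subgroup of $G$. By Lemma~\ref{planar}, we obtain
$$
|t^G|\le \bigl(|R|\,|P|^k\bigr)\bigl(|P|^k\bigr)^2\le q^{39/4}\,q^6\le q^{16},
$$
as required.
\end{proof}

\begin{theorem}\label{planar34}
A planar group of a projective plane of order $q$ has order at most~$q^{34}$.
\end{theorem}
\begin{proof}
We use induction on $q$. Let $G$ be a planar group. If $|G|$ is odd, then $G$ is solvable by the Feit--Thompson theorem \cite{FT}, and we are done by Lemma~\ref{planar}. Otherwise, take an involution $t$ as in Lemma~\ref{invol}. By (B2), its fixed subplane $\cP'$ has order $\sqrt q$.

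The group $C_G(t)$ induces on $\cP'$ a planar group, the order of which is at most $q^{17}$ by induction. Let $L$ be the kernel of this action. By (B1), the fixed subplane of every nonidentity element of $L$ is equal to $\cP'$. Hence $L$ acts semiregularly on the $q-\sqrt q$ points that lie on a given line of $\cP'$ but not in $\cP'$. Thus $|L|\le q$, and
$$
|G|=|t^G|\,|C_G(t)|\le q^{16}\cdot q^{17}\cdot q=q^{34},
$$
which completes the induction.
\end{proof}

{\bf Proof of Theorem~\ref{main}.}
The number of ordered quadrangles of $\cP$ is equal to $q^3(q^3-1)(q^2-1)<q^8$. The stabilizer $G$ of one of them is planar, so $|G|\le q^{34}$ by Theorem~\ref{planar34}. Therefore the collineation group has order less than $q^{42}$.

Now consider the $1$-lacunary action of $G$ of degree $n=q^2$ from Lemma~\ref{planar}. The set $T=G\setminus\{1\}$ has fewer than $n^{34/2}$ elements. By Lemma~\ref{avoid}, there is a tuple $y$ of $34$ points with $G_y=1$. Its entries together with the quadrangle form a base.\bull

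{\bf Proof of Corollary~\ref{wl}.}
Let $V$ be the vertex set of $\cG$. For $y\in V^{m-2}$, the \emph{residue} of $\WL_m(\cG)$ with respect to $y$ is the partition of $V^2$ in which two pairs lie in the same class if their concatenations with $y$ do. It is a coherent configuration, and the edge set is a union of its classes. Let $\cG'$ be a graph not distinguished from $\cG$ by $\WL_m$. By \cite[Lemma~2.1]{CRP}, there is an algebraic isomorphism from this residue to a residue of $\WL_m(\cG')$ that takes the edge set of $\cG$ to that of~$\cG'$.

Choose $y$ so that its first $38$ entries form a base as in Theorem~\ref{main}. An automorphism of $\cG$ fixing a point is a collineation. Therefore the tuples $(y_1,\ldots,y_{38},\alpha)$, $\alpha\in V$, lie in pairwise distinct orbits of $\aut(\cG)$, and hence in pairwise distinct classes of $\pr_{39}\WL_m(\cG)$. It follows that the tuples $(\alpha,\alpha,y_1,\ldots,y_{m-2})$ lie in pairwise distinct classes of $\WL_m(\cG)$. Thus all fibers of the residue are singletons, i.e., the residue is discrete. An algebraic isomorphism from a discrete coherent configuration is induced by a bijection of the points, and this bijection is an isomorphism from $\cG$ to~$\cG'$.\bull

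\subsection{Arbitrary lacunary groups}
Statement (B2) has no counterpart in the definition of a lacunary group. We replace the argument with involutions by the following lemma on abstract groups.

\begin{lemma}\label{block}
There is a positive integer $c_1$ with the following property. Let $G$ be a group whose solvable subgroups have order at most $\nu$. Then there is a set $T\subseteq G\setminus\{1\}$ such that $|T|\le\nu^{c_1}$ and every subgroup disjoint from $T$ has order at most $\nu^{c_1}$.
\end{lemma}
\begin{proof}
If $G$ is solvable, take $T=\varnothing$. Otherwise, let $R$ be the solvable radical of $G$, and let $M=S_1\times\cdots\times S_k$ be the socle of $G/R$. The groups $S_i$ are nonabelian simple, and $G/R$ embeds in $\aut(M)$.

Denote by $I$ the set of all $i$ such that $S_i\cong\alt(d_i)$ with $d_i\ge7$. For $i\in I$, let $P_i$ be a Sylow $2$-subgroup of $S_i$. For $i\notin I$, put $d_i=1$ and choose $P_i\le S_i$ as in Lemma~\ref{simple}(2). In both cases, $|P_i|\ge2^{d_i/3}$. Put $d=d_1+\cdots+d_k$. The preimage of $P_1\times\cdots\times P_k$ in $G$ is solvable, whence
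\begin{equation}\label{dnu}
|R|\prod_{i=1}^k|P_i|\le\nu\qquad\text{and}\qquad 2^d\le\nu^3.
\end{equation}

The group $\aut(M)$ is the direct product of the groups $\aut(S)\wr\sym(e)$, where $S$ runs over the isomorphism types of the $S_i$ and $e$ is the multiplicity of $S$. If $S=\alt(a)$ with $a\ge7$, then $\aut(S)=\sym(a)$, and we let the wreath product act faithfully on $ae$ points. Otherwise, we let it act on $e$ points through $\sym(e)$. This defines a homomorphism $\rho:G\to\sym(d)$ such that
$$
|\ker\rho|\le|R|\prod_{i\notin I}|\aut(S_i)|\le\nu^{c_0}.
$$

Let $T$ consist of all $g\ne1$ for which $\rho(g)$ moves at most $h=\lfloor\log_2d\rfloor$ points. The number of permutations in $\sym(d)$ moving at most $h$ points does not exceed $\binom dh h!\le d^h\le4^d$. So $|T|\le\nu^{c_0+6}$ by \eqref{dnu}.

If a subgroup $H$ is disjoint from $T$, then $\rho$ is injective on $H$, and every nonidentity element of $\rho(H)$ moves more than $\log_2d$ points. By Theorem~\ref{kps} and \eqref{dnu}, we have $|H|\le2^{10d}\le\nu^{30}$. Thus any integer $c_1\ge\max\{c_0+6,30\}$ is suitable.
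\end{proof}

{\bf Proof of Theorem~\ref{lac}.}
Let $G\ne1$ be a $b$-lacunary group of degree $n$. By Theorem~\ref{nilp} and inequality \eqref{pw}, its solvable subgroups have order at most $n^{13(2b+1)/4}\le n^{10b}$. Take the set $T$ from Lemma~\ref{block} for $\nu=n^{10b}$, and put $j=10c_1b(b+1)+1$. Then $\nu^{c_1}<n^{j/(b+1)}$.

By Lemma~\ref{avoid}, there is a $j$-tuple $y$ with $G_y\cap T=\varnothing$. Hence $|G_y|\le\nu^{c_1}$. Applying the same lemma to the set $G_y\setminus\{1\}$, we find a $j$-tuple $z$ with $G_y\cap G_z=1$. Thus $G$ has a base of size at most $2j\le42c_1b^2$.\bull

\section{Applications to generalized polygons}\label{sec:polygons}

\subsection{Preliminaries}
Let $d\ge3$. A \emph{generalized $d$-gon} is a bipartite graph of diameter $d$ and girth $2d$; the vertices of its two parts are called points and lines. In such a graph, a nonbacktracking walk of length less than $d$ is the unique shortest path between its ends. A generalized polygon is \emph{thick} if all its vertices have degree at least~$3$.

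We need the following known facts on finite generalized polygons. For (P1) and (P2), which include the theorems of Feit--Higman, Higman, and Haemers--Roos, see \cite[Sections~1.3, 1.5, and~1.7]{VM}; for (P3), see \cite[2.2.1]{PT}.
\begin{enumerate}
\item[(P1)] A generalized $d$-gon is thick if and only if it contains a cycle of length $2d+2$.
\item[(P2)] A thick generalized $d$-gon has an \emph{order} $(s,t)$: all lines have degree $s+1$, and all points have degree $t+1$. Moreover, $d\in\{3,4,6,8\}$, $s\le t^3$, and $t\le s^3$. For even $d$, the number of edges is equal to
$$
(s+1)(t+1)\bigl(1+st+\cdots+(st)^{d/2-1}\bigr).
$$
\item[(P3)] If a generalized $4$-gon of order $(s,t)$ has a subquadrangle of order $(s',t')$, then $s=s'$ or $s\ge s't'$.
\end{enumerate}

\subsection{The fixed subpolygons}
Let $\cG$ be a finite thick generalized $d$-gon with $d\in\{4,6,8\}$. By (P1), it has a cycle $Z$ of length $2d+2$. Denote by $G$ the pointwise stabilizer of $Z$ in $\aut(\cG)$. For $H\le G$, let $\cG(H)$ be the subgraph induced on the vertices fixed by $H$. The uniqueness of shortest paths implies that
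\begin{enumerate}
\item[(P4)] a nonbacktracking walk of length less than $d$ with both ends in $\cG(H)$ lies in $\cG(H)$.
\end{enumerate}

\begin{lemma}\label{subpol}
For every $H\le G$, the graph $\cG(H)$ is a thick generalized $d$-gon.
\end{lemma}
\begin{proof}
Every vertex of $\cG$ is at distance less than $d$ from one of the ends of a given edge of $Z$. By (P4), it follows that $\cG(H)$ has no isolated vertices. If two vertices $\alpha$ and $\gamma$ of $\cG(H)$ are at distance $d$ in $\cG$, then a neighbor of $\alpha$ in $\cG(H)$ is at distance $d-1$ from $\gamma$. Using (P4) again, we see that $\cG(H)$ has diameter at most~$d$.

This bipartite graph contains the cycle $Z$, so its girth is at most twice its diameter. Since the girth is at least $2d$, the graph is a generalized $d$-gon. It is thick by~(P1).
\end{proof}

\begin{lemma}\label{edges}
The action of $G$ on the edges of $\cG$ is faithful and $18$-lacunary.
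\end{lemma}
\begin{proof}
The group $G$ preserves both parts of $\cG$. Hence the edges fixed by $H\le G$ are exactly the edges of $\cG(H)$. In particular, the action is faithful and $f(G)\ge1$.

Let $H\le K\le G$ and $f(H)>f(K)$. Denote by $(s,t)$ and $(s',t')$ the orders of $\cG(H)$ and $\cG(K)$, respectively, and put $u=\min\{s',t'\}\ge2$. By (P2), we have $s't'\le u^4$ and
$$
f(K)\le\frac94\,s't'\cdot\frac43\,(s't')^{d/2-1}\le3u^{16}\le u^{18}.
$$
Thus to obtain $f(H)^{18}\ge f(K)^{19}$, it suffices to verify that
\begin{equation}\label{growth}
f(H)\ge u\,f(K).
\end{equation}
Note that $s\ge s'$ and $t\ge t'$, and at least one of these inequalities is strict.

Let $d=4$. Interchanging points and lines if necessary, we may assume that $s>s'$. Then $s\ge s't'$ by (P3), and
$$
\frac{f(H)}{f(K)}\ge\frac{(s+1)(st+1)}{(s'+1)(s't'+1)}\ge\frac{s'(t')^2+1}{s'+1}\ge t'\ge u.
$$

Let $d\ge6$. Now we may assume that $t>t'$. Consider the nonbacktracking walks $(\alpha,\ell,\gamma,\ell')$ in $\cG(H)$ such that $\alpha$ is a point of $\cG(K)$ and the line $\ell$ is not in $\cG(K)$. Since $\cG(K)$ has $f(K)/(t'+1)$ points, the number of these walks is equal to
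$$
\frac{f(K)}{t'+1}\,(t-t')\,st\ge s\,f(K).
$$
We claim that $\gamma$ determines $\alpha$ and $\ell$. Suppose that two of the walks begin with distinct triples $(\alpha,\ell,\gamma)$ and $(\alpha_1,\ell_1,\gamma)$. If $\ell=\ell_1$, consider the walk $(\alpha,\ell,\alpha_1)$; otherwise, consider the walk $(\alpha,\ell,\gamma,\ell_1,\alpha_1)$. In either case the walk is nonbacktracking, has length less than $d$, and has both ends in $\cG(K)$. By (P4), the line $\ell$ belongs to $\cG(K)$, a contradiction.

By the claim, distinct walks have distinct last edges. Hence $f(H)\ge s\,f(K)$, which proves~\eqref{growth}.
\end{proof}

\subsection{Proof of Theorem~\ref{polygons}}
For $d=3$, the statement follows from Theorem~\ref{main}. Otherwise, $d\in\{4,6,8\}$ by (P2). By Lemma~\ref{edges} and Theorem~\ref{lac}, there is a set of at most $18^2c$ edges whose pointwise stabilizer in $G$ is trivial. The ends of these edges together with the vertices of $Z$ form a base of $\aut(\cG)$ of size at most $2\cdot18^2c+18$. The bound on the order follows, because an automorphism is determined by the images of the elements of a base.\bull

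\end{document}
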